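# Weighted covolumes and Mahler's problem for polynomials of unbounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate integer polynomials at a typical point uniformly in the degree $n$ and the height $H$. For almost every real $\xi$ we prove that $|P(\xi)|\ge c^nH^{-(1+\varepsilon)n}$. Together with the complex analogue, this determines the type of almost all numbers in Sprindžuk's classification. In several variables we find the exact constant in Chudnovsky's problem. The method also lowers from $2$ to $7/4$ the exponent in the Kaloshin–Rodnianski bound for words in a generic pair of elements of $\mathrm{SU}(2)$.

## 0. Introduction

The subject of this paper goes back to 1932, when K. Mahler [Ma] conjectured that at almost every number, integer polynomials of a given degree are essentially no smaller than the box principle forces them to be. V. Sprindžuk [Sp2] proved this in the 1960s. In 1998 D. Kleinbock and G. A. Margulis [KM] gave a proof based on nondivergence in the space of lattices. It works in any number of variables, and was carried over to complex variables in [K1].

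Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, and put $\nu=\dim_{\mathbb R}\mathbb K$. Denote by $\mathcal P_m(n,H)$ the set of nonzero $P\in\mathbb Z[X_1,\dots,X_m]$ of total degree at most $n$ whose height (the largest modulus of a coefficient) is at most $H$. Put $N=N_n=\binom{n+m}{m}$. By the box principle, for every $\xi\in\mathbb K^m$ there is $C$ such that for all $n,H\ge1$
$$|P(\xi)|\le C^nH^{1-N/\nu}\quad\text{for some }P\in\mathcal P_m(n,H).\tag{0.1}$$
The results just mentioned contain the following converse.

**Theorem 0.1** [Sp2, KM, K1]. *Fix $m$ and $n$. For almost every $\xi\in\mathbb K^m$ and every $\varepsilon>0$ there is $c>0$ such that $|P(\xi)|\ge cH^{1-N/\nu-\varepsilon}$ for all $H\ge1$ and $P\in\mathcal P_m(n,H)$.*

This says nothing when the degree grows. That regime was brought forward by Sprindžuk [Sp1] in 1962; see [Bu, Chapter 8]. For transcendental $\xi\in\mathbb K$ let $w_n(\xi,H)$ be the minimum of $|P(\xi)|$ over $\mathcal P_1(n,H)$. Sprindžuk classified numbers by their *order*
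$$\sup_H\,\limsup_{n\to\infty}\frac{\log\log(1/w_n(\xi,H))}{\log n}$$
and their *type*, which for numbers of order $1$ is
$$\limsup_{H\to\infty}\,\limsup_{n\to\infty}\frac{\log(1/w_n(\xi,H))}{n\log H}.$$
The counterpart of Mahler's problem is to find both invariants for almost all $\xi$.

The order is $1$, as Sprindžuk conjectured; this is due to G. Chudnovsky [Ch] and M. Amou [Am]. The sharpest estimate known to us, by Amou and Y. Bugeaud [AB1–2], has the form
$$|P(\xi)|\ge\exp\big(-(2+\varepsilon)n\log H-O(n\log n)\big).\tag{0.2}$$
Because of the term $n\log n$ it gives no bound for the type. Counting zeros near $\xi$ gives the exponent $O(n\log^2H)$, which gives none either. As far as we know, the type of a typical number has not even been shown to be finite.

Our main result removes the term $n\log n$ from (0.2) and replaces $2$ by the best possible constant.

**Theorem 0.2.** *For almost every $\xi\in\mathbb K$ and every $\varepsilon>0$ there is $c>0$ such that*
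$$|P(\xi)|\ge c^{\,n}H^{-(1/\nu+\varepsilon)n}\qquad\text{for all }n,H\ge1\text{ and }P\in\mathcal P_1(n,H).$$
*Consequently, by (0.1), almost every real number has type $1$ and almost every complex number has type $1/2$.*

In several variables put $t(P)=\deg P+\log H(P)$. Chudnovsky conjectured that $-\log|P(\xi)|=O(t(P)^{m+1})$ for almost all $\xi$. Yu. Nesterenko [N] had obtained the exponent $m+2$. The conjecture was proved by F. Amoroso [Ao] over $\mathbb C$ and by S. Mikhailov [Mi] over $\mathbb R$. We separate the degree from the height and find the constant.

**Theorem 0.3.** *For almost every $\xi\in\mathbb K^m$ and every $\varepsilon>0$ there is $C$ such that*
$$|P(\xi)|\ge(2n)^{-CN}H^{-(1/\nu+\varepsilon)N}\qquad\text{for all }n,H\ge1\text{ and }P\in\mathcal P_m(n,H).$$
*In particular, for almost every $\xi$,*
$$\limsup_{t(P)\to\infty}\frac{-\log|P(\xi)|}{t(P)^{m+1}}=\frac{m^m}{\nu\,m!\,(m+1)^{m+1}}.\tag{0.3}$$

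Polynomials of unbounded degree also arise as traces of words. A. Gamburd, D. Jakobson and P. Sarnak [GJS] asked whether, for almost every pair in $\mathrm{SU}(2)$, nontrivial words of length $n$ stay at distance $e^{-Cn}$ from the identity. The best bound known to us is $e^{-Cn^2}$, due to V. Kaloshin and I. Rodnianski [KR]. We do not settle this question, but we lower the exponent.

**Theorem 0.4.** *For Haar almost every $(a,b)\in\mathrm{SU}(2)^2$ there is $C$ such that $\|w(a,b)-I\|\ge\exp(-C|w|^{7/4})$ for every nontrivial reduced word $w$.*

Our starting point is the idea by which Kleinbock [K2] sharpened the nondivergence estimates: the covolume of a subgroup of rank $j$ should be compared with $\rho^j$. With this weight, adjoining a vector of length at most $\rho$ to a subgroup costs nothing. The estimate of [K2] itself cannot be used here, since its induction over flags produces a constant exponential in the dimension. We therefore keep the weights and drop the induction. The maximum of $\rho^{\operatorname{rk}\Gamma}/\|\Gamma\|$ becomes a potential, which must decrease at every order of magnitude attained by the values $P(\xi)$.

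In §1 we show that at a typical point these orders of magnitude have no long gaps. The potential is studied in §2. In §3 we close the remaining gaps and prove Theorem 0.3. Small heights need a further counting argument, which is given in §4 and completes the proof of Theorem 0.2. Theorem 0.4 is proved in §5, and §6 lists open questions.

## 1. Preliminaries (good functions, levels, nets)

Lebesgue measure is denoted by $\lambda$, and balls are closed. Constants $C,c$ and implied constants may depend on $m$, $\xi$, $\varepsilon$ and fixed balls, but never on degrees or heights. We always discard the null set of points with algebraically dependent coordinates.

As in [KM], a function $f$ is *$(C,\alpha)$-good* on $U$ if for every ball $B\subset U$ and every $\delta>0$
$$\lambda\big(\{x\in B:|f(x)|<\delta\sup\nolimits_B|f|\}\big)\le C\delta^\alpha\lambda(B).$$

**Lemma 1.1.** *(a) A complex polynomial $P$ of degree at most $n$ is $(4\nu m,1/n)$-good on $\mathbb K^m$.*

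*(b) For each ball $B\subset\mathbb K^m$ there is $C$ such that $\sup_B|P|>e^{-Cn}$ for all $n,H\ge1$ and $P\in\mathcal P_m(n,H)$.*

*Proof.* By [BG], a real polynomial $f$ of degree at most $k$ on $\mathbb R^d$ satisfies
$$\sup\nolimits_B|f|\le\big(4d\,\lambda(B)/\lambda(E)\big)^k\sup\nolimits_E|f|$$
for every ball $B$ and every $E\subset B$ of positive measure. Applying this to $|P|^2$ gives (a).

By Chebyshev's inequality, the coefficients of a polynomial of degree at most $n$ in one variable are at most $C^n$ times its supremum on a fixed segment. Using this in each variable gives (b). ∎

In one variable and inside the unit disc, the height can take the place of the degree. This use of Jensen's formula is standard; compare [V].

**Lemma 1.2.** *Let $0<\theta<1$. There is $C$ such that every $P\in\mathbb Z[X]$ with $P(0)\neq0$ and height at most $e^h$, $h\ge1$, factors as*
$$P(z)=U(z)\prod_{i=1}^k(z-\alpha_i),\qquad k\le Ch,\quad|\alpha_i|<1,$$
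*where $\big|\log|U(z)|\big|\le Ch$ and $|U'(z)/U(z)|\le Ch$ for $|z|\le\theta$.*

*Consequently, for a fixed ball $B\subset\mathbb K$ with $3B\subset\{|z|\le\theta\}$ and a suitable $C'$, such a polynomial is $(C',1/(C'h))$-good on $3B$ and satisfies $\sup_B|P|>e^{-C'h}$.*

*Proof.* Take $\theta<\theta_1<\theta_2<1$. We have $|P(0)|\ge1$, and $|P|\le e^h/(1-\theta_2)$ on $|z|\le\theta_2$. By Jensen's formula $P$ has $O(h)$ zeros $\alpha_i$ in $|z|\le\theta_1$.

Then $|U(0)|\ge1$, and by the maximum principle $|U|\le e^{C_1h}$ on $|z|\le\theta_2$. Thus $C_1h-\log|U|$ is a nonnegative harmonic function on $|z|<\theta_1$, at most $C_1h$ at the origin. Harnack's inequality and the gradient estimate give the bounds for $U$.

The last assertion follows from Lemma 1.1(a) applied to $\prod(z-\alpha_i)$, and from the fact that a monic polynomial of degree $k$ reaches $(r/2)^k$ on any segment of length $2r$. ∎

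We call $-\log|f(x)|$ the *level* of $f$ at $x$. A set $S\subset\mathbb R$ is a *$g$-net* for an interval $I$ if every point of $I$ is within $g$ of a point of $S$. The next lemma is the covering step of [KM], applied to functions rather than to subgroups.

**Lemma 1.3.** *Let $B\subset\mathbb R^d$ be a ball, and let $\mathcal F$ be a finite family of continuous $(C,\alpha)$-good functions on $3B$, each with $\sup_B|f|>e^{-a}$. Let $g>0$ and $M\ge a$. Then all $x\in B$ outside a set of measure at most*
$$C_dC\Big(1+\frac{M-a}g\Big)e^{-\alpha g}\lambda(B)$$
*have the following property. If $L\le M$ and some member of $\mathcal F$ has level at least $L$ at $x$, then the levels of $\mathcal F$ at $x$ form a $g$-net for $[a,L]$.*

*Proof.* For $t\ge a$ let $X_t$ be the set of $x\in B$ at which some level exceeds $t+g$ but none lies in $[t,t+g]$.

Given $x\in X_t$, choose $f\in\mathcal F$ with $|f(x)|<e^{-t-g}$. By continuity there is a ball $B_x\subset3B$ centered at $x$ with $\sup_{B_x}|f|=e^{-t}$. At every point of $B_x\cap X_t$ the level of $f$ is at least $t$, hence greater than $t+g$. So $\lambda(B_x\cap X_t)\le Ce^{-\alpha g}\lambda(B_x)$. Besicovitch's covering theorem gives $\lambda(X_t)\le C_dCe^{-\alpha g}\lambda(B)$.

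Remove the sets $X_t$ with $t=a+ig\le M$, $i=0,1,\dots$. A point $s\in[a,L]$ lies in one of the corresponding intervals $[t,t+g]$. If some level exceeds $t+g$, this interval contains a level because $x\notin X_t$. Otherwise the largest level lies in $[s,t+g]$. ∎

## 2. Weighted covolumes and the length of a net

Given a Euclidean norm on $\mathbb R^k$ and a subgroup $\Gamma\subset\mathbb Z^k$, let $\|\Gamma\|$ be the covolume of $\Gamma$ in its real span $\Gamma_{\mathbb R}$, with $\|\{0\}\|=1$. For $\rho\ge1$ put
$$\Phi=\max_{\Gamma\subset\mathbb Z^k}\frac{\rho^{\operatorname{rk}\Gamma}}{\|\Gamma\|}.$$
The maximum is attained, since only finitely many subgroups have covolume below a given bound. The weights are those of [K2]. Related maxima appear in [EMM] and in the canonical filtration of a lattice [Gr].

**Lemma 2.1.** *Let $\|\cdot\|\le\|\cdot\|'$ be Euclidean norms, and let $\Phi,\Phi'$ be the corresponding maxima. If $\Delta\subset\mathbb Z^k$ is generated by vectors $v$ with $\|v\|'\le\rho$, then*
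$$\Phi\ge\Phi'\cdot\frac{\|\Delta\|'}{\|\Delta\|}.$$

*Proof.* Among the subgroups attaining $\Phi'$ choose $\Gamma$ of largest rank. Suppose that a generator $v$ of $\Delta$ is not in $\Gamma_{\mathbb R}$. Then $\|\Gamma+\mathbb Zv\|'\le\rho\|\Gamma\|'$, so $\Gamma+\mathbb Zv$ also attains $\Phi'$, a contradiction. Hence $\Delta_{\mathbb R}\subset\Gamma_{\mathbb R}$.

Now $\|\Gamma\|'/\|\Gamma\|$ is the ratio of the two volume forms on $\Gamma_{\mathbb R}$. It is the product of the corresponding ratios on $\Delta_{\mathbb R}$ and on $\Gamma_{\mathbb R}/\Delta_{\mathbb R}$. The second factor is at least $1$, because the quotient norms obey the same inequality as the original ones. Therefore
$$\Phi\ge\frac{\rho^{\operatorname{rk}\Gamma}}{\|\Gamma\|}=\Phi'\frac{\|\Gamma\|'}{\|\Gamma\|}\ge\Phi'\frac{\|\Delta\|'}{\|\Delta\|}.\qquad∎$$

No constant depending on $k$ has appeared, so the lemma can be applied as many times as we wish.

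**Proposition 2.2.** *Let $\xi\in\mathbb K^m$, with $\xi_1\notin\mathbb R$ if $\mathbb K=\mathbb C$. There is $C$ with the following property. If $g\ge C$ and the levels of $\mathcal P_m(n,H)$ at $\xi$ form a $g$-net for an interval of length $\Lambda$, then*
$$(\nu-C/g)\,\Lambda\le N_{n+1}\big(\log H+\tfrac12\log N_{n+1}+3g+C\big).$$

*Proof.* Let $k=N_{n+1}$, and identify the real polynomials of degree at most $n+1$ with $\mathbb R^k$, with its standard norm $|\cdot|$. Put
$$Q=\sqrt k\,H,\qquad b=1+|\xi_1|,\qquad\rho=2bQe^{3g},\qquad\|F\|_t^2=|F|^2+Q^2e^{2t}|F(\xi)|^2.$$
Let $\Phi_t$ be the maximum attached to $\|\cdot\|_t$. Subgroups of $\mathbb Z^k$ have covolume at least $1$ for $|\cdot|$, so
$$1\le\Phi_t\le\rho^k.\tag{2.1}$$

Let $s$ be a point of the interval and put $t=s+g$. Choose $P\in\mathcal P_m(n,H)$ with level within $g$ of $s$. Then $v=Qe^t|P(\xi)|$ lies in $[Q,Qe^{2g}]$.

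Let $\Delta$ be generated by $P$ if $\nu=1$, and by $P$ and $X_1P$ if $\nu=2$. Each generator has norm at most $2bv$ at time $t$, and at most $2be^gv\le\rho$ at time $t+g$. In particular $\|\Delta\|_t\le(2bv)^\nu$.

The map $F\mapsto Qe^{t+g}F(\xi)\in\mathbb K$ does not increase lengths for $\|\cdot\|_{t+g}$. Hence $\|\Delta\|_{t+g}\ge c(e^gv)^\nu$, where $c=1$ if $\nu=1$ and $c=|\operatorname{Im}\xi_1|$ if $\nu=2$. Lemma 2.1 now gives
$$\Phi_t\ge e^{\nu g-C}\Phi_{t+g}.$$
Let $s$ run through the interval in steps of length $g$. This yields at least $\Lambda/g$ consecutive inequalities. Multiplying them and using (2.1) proves the proposition. ∎

## 3. Closing the gaps and Theorem 0.3

For polynomials of degree $n$, Lemma 1.3 leaves gaps of length about $n\log n$, which is too much for Proposition 2.2. Since levels add under multiplication, the gaps can be filled by auxiliary factors.

**Lemma 3.1.** *Let $A\ge1$. For almost every $\zeta\in\mathbb K$ there is $C$ such that for all large $d$ the levels of $\mathcal P_1(2d,d^{3A+3})$ at $\zeta$ form a $C$-net for an interval $[u,u+Ad\log d]$ with $|u|\le Cd$.*

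*Proof.* Replacing $G(X)$ by $X^{2d}G(1/X)$ and $\zeta$ by $1/\zeta$ shifts all levels by the same amount, which is $O(d)$. So we may assume that $\zeta\neq0$ lies in a ball $B$ with $3B$ inside the open unit disc.

Let $\mathcal F$ consist of the $G\in\mathcal P_1(d,d^{3A+3})$ with $G(0)\ne0$. Take the polynomial given by (0.1) and divide it by a power of $X$, which changes its level by $O(d)$. For large $d$ we obtain a member of $\mathcal F$ with level at least $M=(A+\frac12)d\log d$ at $\zeta$.

By Lemma 1.2 we can apply Lemma 1.3 with $1/\alpha=O(\log d)$, $a=O(\log d)$ and $g=4\alpha^{-1}\log d$. The exceptional set has measure $O(d^{-3}\log d)$. By the Borel–Cantelli lemma, for almost every $\zeta$ and all large $d$, the levels of $\mathcal F$ form a $g$-net for $[a,M]$, with $g=O(\log^2d)$.

For large $d$ the levels of $1,X,\dots,X^d$ form a $C$-net for $[0,2g]$. Hence the levels of the products $X^iG$ form a $C$-net for $[a+g,M+g]$. ∎

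For positive integers $n,h$ put $T=n+h$. Let $L=L(\xi,n,h)$ be the smaller of $NT^2$ and the largest level of $\mathcal P_m(n,e^h)$ at $\xi$.

**Proposition 3.2.** *Let $0<\varepsilon\le\frac12$. For almost every $\xi\in\mathbb K^m$ there is $C$ such that the following hold for all large $n$ and all $h\in\mathbb N$.*

*(a) The levels of $\mathcal P_m(n,e^h)$ at $\xi$ form a $g_1$-net for $[0,L]$, where $g_1=(m+5)n\log T$.*

*(b) If $h\le n^2$, the levels of $\mathcal P_m(n+2\lceil\varepsilon n\rceil,n^Ce^h)$ at $\xi$ form a $C$-net for $[Cn,L-Cn]$.*

*Proof.* (a) On a fixed ball apply Lemmas 1.1 and 1.3 with $\alpha=1/n$, $a=Cn$, $g=g_1$ and $M=NT^2$. The exceptional set has measure $O(T^{m+2}T^{-m-5})=O(T^{-3})$, which is summable over $(n,h)$. So almost surely the levels form a $g_1$-net for $[Cn,L]$ once $n$ is large. The constant polynomial $1$ has level $0$ and takes care of $[0,Cn]$.

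(b) Apply Lemma 3.1 with $\zeta=\xi_1$, $d=\lceil\varepsilon n\rceil$ and $A=12(m+5)/\varepsilon$. For large $n$ we have $\log T\le3\log n$, and so $Ad\log d\ge2g_1$.

Given $t\in[u,u+L]$, there is $P\in\mathcal P_m(n,e^h)$ whose level $s$ satisfies $t-s\in[u,u+2g_1]$. Indeed, take $P=1$ if $t-u\le g_1$, and otherwise apply (a) to the point $t-u-g_1$. By Lemma 3.1 there is $G\in\mathcal P_1(2d,d^{3A+3})$ whose level at $\xi_1$ is within $C$ of $t-s$. The product $P\cdot G(X_1)$ has the required degree and height, and its level is within $C$ of $t$. ∎

*Proof of Theorem 0.3.* Theorem 0.1 disposes of any finite number of degrees, so let $n$ be large. It is enough to treat $H=e^h$ with $h\in\mathbb N$. Note that $N_{n'}\le(n'/n)^mN_n$ for $n'\ge n$.

If $h>n^2$, then $g_1\le\varepsilon h$. Propositions 3.2(a) and 2.2 give
$$(\nu-\varepsilon)L\le(1+\varepsilon)^mN\big((1+3\varepsilon)h+C\log n\big).$$
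If $h\le n^2$, we use Proposition 3.2(b), and Proposition 2.2 with $g=\log n$. This gives
$$(\nu-\varepsilon)(L-2Cn)\le(1+3\varepsilon)^mN(h+C\log n).$$
In both cases
$$L\le(1/\nu+C_m\varepsilon)Nh+CN\log n,$$
where $C_m$ depends only on $m$. For large $n$ the right side is less than $NT^2$, so $L$ is the largest level itself. As $\varepsilon$ is arbitrary, the first assertion follows.

The maximum of $n^mh$ subject to $n+h=t$ is $m^mt^{m+1}/(m+1)^{m+1}$. Together with $N\le(n+m)^m/m!$ this gives the upper bound in (0.3). The lower bound is (0.1) with $n=\lfloor mt/(m+1)\rfloor$ and $\log H=t/(m+1)$. ∎

## 4. Small heights and Theorem 0.2

The term $N\log n$ above cannot be avoided by Proposition 2.2, because the Euclidean norm of a polynomial can exceed its height by a factor $\sqrt N$. For small heights we therefore count lattice points instead of measuring covolumes. To keep this count small we use only a few scales, and at each of them we find exponentially many polynomials with separated values. The separation comes from counting coincidences, as in Kaufman's proof of the projection theorem [Ka].

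**Proposition 4.1.** *Let $B\subset\mathbb K$ be a ball inside the open unit disc. There is $A$ such that the following holds for all large $n$ and all integers $1\le h\le\log^2n$. Put*
$$L=\lceil nh/\nu+An\log(2h)\rceil.$$
*Then the set $E$ of $x\in B$ such that $|P(x)|<e^{-L}$ for some $P\in\mathcal P_1(n,e^h)$ with $P(0)\ne0$ has measure at most $n^{-2}$.*

*Proof.* Implied constants will depend only on $B$. We choose $A$ at the end, and $n$ is large in terms of $A$ and $B$. Put
$$\kappa=\exp(-\log^4n),\qquad w=n/h^2,\qquad w'=w+\log^7n.$$
We write $a\lessapprox b$ for $a\le b\exp(O(\log^6n))$, and $a\approx b$ if also $b\lessapprox a$. Suppose that $\lambda(E)>n^{-2}$.

*Step 1: fixing the distances to the zeros.* For $x\in E$ let $P_x$ be the first polynomial, in some fixed order, that witnesses $x\in E$. Factor it as in Lemma 1.2. Let $s_i$ be the largest integer in $[0,L]$ with $|x-\alpha_i|\le2e^{-s_i}$. Then
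$$\textstyle\sum_i s_i\ge L-Ch.$$
This is clear if some $s_i$ equals $L$, and otherwise it follows from $|P_x(x)|<e^{-L}$.

There are only $\exp(O(\log^3n))$ possible tuples $(s_1,\dots,s_k)$. So the tuple is constant on a Borel set $E'\subset E$ with $\lambda(E')\ge\kappa^{1/2}$.

Put $\phi(\sigma)=\sum_i\min(s_i,\sigma)$. For each positive integer $a$ with $aw'<L-Ch$, define $\sigma_a<\max s_i$ by $\phi(\sigma_a)=aw'$. Call $a$ *regular* if $\sigma_a$ is at distance at least $3w$ from $0$ and from every $s_i$.

The slope of $\phi$ is at most $k=O(h)$. Hence each of the $k+1$ excluded intervals contains $O(h)$ of the $\sigma_a$, and $O(h^2)$ indices are irregular. Also $L/w\le(A+2)h^3$. So the number $r$ of regular indices satisfies
$$r\le(A+2)h^3,\qquad rw\ge L-O(n).\tag{4.1}$$

*Step 2: the shape of $P_x$ at a regular scale.* Fix a regular $a$, and put $\sigma=\sigma_a$, $R=e^{-\sigma}$ and $j=\#\{i:s_i>\sigma\}\ge1$. Let $x\in E'$ and $y\in B$ satisfy $\kappa^2R\le|y-x|\le2R$.

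If $s_i>\sigma$, then $|x-\alpha_i|\le2e^{-3w}R$. If $s_i<\sigma$, then $|y-\alpha_i|\asymp e^{-s_i}\ge e^{3w}R$. Moreover $R\le e^{-3w}$. With the bounds for $U$ in Lemma 1.2, these facts give
$$|P_x(y)|\approx e^{-aw'},\qquad\frac{P_x'(y)}{P_x(y)}=\frac j{y-x}+O\Big(\frac{e^{-2w}}R\Big).\tag{4.2}$$

*Step 3: many separated values.* We claim that for all $y\in E'$ outside a set of measure $O(\kappa)$ there is a set $\mathcal B_a\subset\mathcal P_1(n,e^h)$ such that
$$e^{\nu w}\lessapprox\#\mathcal B_a,\qquad|P(y)|\lessapprox e^{-aw'},\qquad|P(y)-\tilde P(y)|>e^{-aw'-w}\tag{4.3}$$
for all $P\ne\tilde P$ in $\mathcal B_a$.

Tile $\mathbb K$ by intervals or squares $J$ of side $R$. Discard those with $\lambda(E'\cap J)<\kappa R^\nu$; this removes a subset of $E'$ of measure $O(\kappa)$. In a remaining $J$ choose a maximal $e^{-w}R$-separated set $Y\subset E'\cap J$. Then $\#Y\gg\kappa e^{\nu w}$.

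For $y\in J\cap B$ let $Y_y$ consist of the points of $Y$ at distance at least $\kappa^2R$ from $y$. It omits $O(\kappa^{2\nu}e^{\nu w})$ points of $Y$, so $\#Y_y\ge\#Y/2$. Say that distinct $x,x'\in Y_y$ *collide at $y$* if
$$|P_x(y)-P_{x'}(y)|\le e^{-aw'-w}.$$

Fix $x\ne x'$ in $Y$ and put $f=P_x/P_{x'}$. At a point $y$ where they collide, (4.2) gives $|f(y)|\approx1$, $|f(y)-1|\lessapprox e^{-w}$ and
$$\Big|\frac{f'(y)}{f(y)}\Big|\ge\frac{j\,|x-x'|}{|y-x|\,|y-x'|}-O\Big(\frac{e^{-2w}}R\Big)\ge\frac{|x-x'|}{4R^2}.$$
In particular, if such a point exists then $f$ is nonconstant, and so takes each value at most $n$ times. By the change of variables formula, the set of such $y$ has measure
$$\lessapprox R^\nu\big(e^{-w}R/|x-x'|\big)^\nu.$$

Since $Y$ is separated, $\sum_{x'\ne x}(e^{-w}R/|x-x'|)^\nu=O(w)$ for each $x\in Y$. Therefore the integral over $y$ of the number of colliding pairs is $\lessapprox R^\nu\#Y$. By Markov's inequality, outside a subset of $J$ of measure $\kappa R^\nu$ there are $\lessapprox\#Y$ colliding pairs.

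A graph with $V$ vertices and $D$ edges has an independent set of size at least $V^2/(V+2D)$. So for these $y$ there is a collision-free subset of $Y_y$ of size $\approx\#Y$. The corresponding polynomials $P_x$ satisfy (4.3). Summing over the $O(R^{-\nu})$ tiles that meet $B$ proves the claim.

*Step 4: counting.* Since $r\cdot O(\kappa)<\kappa^{1/2}$, some $y\in E'$ satisfies (4.3) for every regular $a$. Consider all sums $\sum_aP_a$ over the regular indices, with $P_a\in\mathcal B_a$.

Different choices give different values at $y$. Indeed, let $a$ be the first index at which two choices differ. That term contributes more than $e^{-aw'-w}$ to the difference. All later terms together contribute
$$\lessapprox e^{-(a+1)w'}=e^{-aw'-w}\exp(-\log^7n),$$
which is smaller.

The sums are integer polynomials of degree at most $n$ and height at most $re^h$. Hence
$$r\big(\nu w-O(\log^6n)\big)\le(n+1)\log(2re^h+1).$$
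By (4.1) this implies
$$\nu L\le nh+3n\log h+n\log(A+2)+O(n).$$
From the definition of $L$ we obtain $A\log(2h)\le3\log h+\log(A+2)+O(1)$. If $A$ is large enough, this is false for every $h\ge1$. ∎

*Proof of Theorem 0.2.* Passing to reciprocal polynomials, we may assume that $0<|\xi|<1$. At the cost of a factor $|\xi|^n$ we may assume that $P(0)\ne0$. As before it is enough to take $H=e^h$ with $h\in\mathbb N$. Theorem 0.1 handles any finite number of degrees, because $(n+1)/\nu-1\le n/\nu$.

The measures in Proposition 4.1 are summable over all $n$ and $h\le\log^2n$. So for almost every $\xi$, all large $n$ and all such $h$,
$$-\log|P(\xi)|\le nh/\nu+An\log(2h)+1\le(1/\nu+\varepsilon)nh+Cn.\tag{4.4}$$
For $h>\log^2n$ and large $n$, Theorem 0.3 gives
$$-\log|P(\xi)|\le(1/\nu+\varepsilon)(n+1)h+C(n+1)\log(2n)\le(1/\nu+2\varepsilon)nh.$$
This proves the estimate. Combined with (0.1), it shows that the order is $1$ and the type is $1/\nu$. ∎

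## 5. Algebraic points and Theorem 0.4

In this section $\mathbb K=\mathbb R$. We use the nets of §3 to construct many algebraic points near a typical $\xi$, and then apply Liouville's inequality at one of them. Trading $\xi$ for an algebraic point is a familiar device in transcendence theory; see [Ph].

For an algebraic point $\alpha$, let $D(\alpha)$ be its degree and $\hat h(\alpha)$ the absolute logarithmic Weil height of $(1:\alpha)$. We need two standard facts.

- *Arithmetic Bézout inequality* (see [KPS, §2]). If $\alpha$ is an isolated common zero in $\mathbb C^m$ of $m$ members of $\mathcal P_m(d,e^h)$, then $D(\alpha)\le d^m$ and $D(\alpha)\hat h(\alpha)\le C_md^{m-1}(h+d)$.
- *Liouville's inequality* (see [W, Chapter 3]). If $P\in\mathcal P_m(n,H)$ and $P(\alpha)\neq0$, then $-\log|P(\alpha)|\le D(\alpha)\big(\log(NH)+n\hat h(\alpha)\big)$.

**Proposition 5.1.** *For almost every $\xi\in\mathbb R^m$ there are $c,C>0$ such that the following holds for all large $d$, with $r=\exp(-cd^{m+1})$. If $3mn^2\le e^d$ and $P\in\mathcal P_m(n,H)$, then*
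$$\sup_{B(\xi,r)}|P|\ge\exp\big(-Cd^m(n+\log H)\big).$$

*Proof.* Apply Proposition 3.2(b) with $\varepsilon=\frac12$ and with both parameters equal to $d$. By (0.1), the levels of $\mathcal P_m(3d,e^{2d})$ at $\xi$ form a $C$-net for $[Cd,2cd^{m+1}]$, for some $c>0$.

So whenever $r<|v|\le1$, this family contains a polynomial $F$ with $e^{-C'd}|v|\le|F(\xi)|\le|v|/2$. Subtracting from $v$ an integer multiple of $F(\xi)$, with multiplier at most $e^{C'd}$, we can at least halve $|v|$. After $O(d^{m+1})$ steps we conclude that every $v\in[-1,1]$ is within $r$ of $G(\xi)$, for some integer polynomial $G$ of degree at most $3d$ and height $e^{O(d)}$.

Choose $C_1$ such that every $m$-tuple of such polynomials has derivative of norm at most $e^{C_1d}$ on $B(\xi,1)$. Put $K=\lceil e^{(C_1+2)d}\rceil$.

Let $\eta$ be a point of $B(\xi,r)$ at which $|P|$ attains its maximum $S$. For each $i$ choose an integer $p_i$ with $|K\eta_i-p_i|\le1$, and then $G_i$ as above with $|p_i+G_i(\xi)-K\eta_i|\le r$. Consider the map
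$$\Theta=\big((p_i+G_i)/K\big)_{i=1}^m.$$
It has Lipschitz constant at most $e^{-2d}$ on $B(\xi,1)$, and $|\Theta(\eta)-\eta|\le2e^{-2d}r$. Hence it has a fixed point $\alpha$ with $|\alpha-\eta|\le e^{-d}r$.

The point $\alpha$ is a common zero of the integer polynomials $KX_i-p_i-G_i$, whose Jacobian there is invertible. So it is an isolated zero. These polynomials have degree at most $3d$ and height $e^{O(d)}$. Thus both $D(\alpha)$ and $D(\alpha)\hat h(\alpha)$ are $O(d^m)$.

By Markov's inequality for a ball [Ke], $|\partial^\beta P(\eta)|\le(n^2/r)^{|\beta|}S$ for every multi-index $\beta$. Taylor's formula gives
$$|P(\alpha)-P(\eta)|\le\big(\exp(mn^2e^{-d})-1\big)S\le S/2.$$
Therefore $0<|P(\alpha)|\le3S/2$, and Liouville's inequality finishes the proof. ∎

**Theorem 5.2.** *Let $A\in\mathbb N$, and for each $n$ let $\mathcal F_n\subset\mathcal P_m(An,e^{An})$ have at most $e^{An}$ elements. Then for almost every $\xi\in\mathbb R^m$ there is $C$ such that*
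$$|P(\xi)|\ge\exp\big(-Cn^{2-\frac1{m+1}}\big)\qquad\text{for all }n\text{ and }P\in\mathcal F_n.$$

*Proof.* Put $\sigma=(A+1)n$. Let $q$ be a nonzero polynomial in one variable of degree at most $An$. The inequality $|q'(x)|>e^\sigma|q(x)|$ forces $x$ to lie within $Ane^{-\sigma}$ of a zero of $q$. By Fubini's theorem, for any $F$ of degree at most $An$ and any $i$, the set $\{|\partial_iF|>e^\sigma|F|\}$ meets a fixed cube in measure $O(n^2e^{-\sigma})$.

Apply this to all partial derivatives $F=\partial^\beta P$ of all $P\in\mathcal F_n$. The total measure is $O(n^{m+2}e^{-n})$, which is summable. So for almost every $\xi$ and all large $n$, induction on $|\beta|$ gives $|\partial^\beta P(\xi)|\le e^{\sigma|\beta|}|P(\xi)|$ for all $\beta$ and all $P\in\mathcal F_n$. By Taylor's formula,
$$\sup_{B(\xi,e^{-\sigma})}|P|\le e^m|P(\xi)|.$$
Now use Proposition 5.1 with $d=\lceil(\sigma/c)^{1/(m+1)}\rceil$, for which $r\le e^{-\sigma}$. The finitely many remaining $n$ are absorbed into $C$. ∎

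*Proof of Theorem 0.4.* Put $(x,y,z)=(\operatorname{tr}a,\operatorname{tr}b,\operatorname{tr}ab)$. The Cayley–Hamilton theorem gives
$$a^2=xa-I,\qquad b^2=yb-I,\qquad ab+ba=ya+xb+(z-xy)I.$$
So multiplication by $a^{\pm1}$ and $b^{\pm1}$ acts on $I,a,b,ab$ through fixed matrices with entries in $\mathbb Z[x,y,z]$. It follows that for $|w|\le n$, in the operator norm,
$$\|w(a,b)-I\|^2=2-\operatorname{tr}w(a,b)$$
is an integer polynomial in $x,y,z$ of degree $O(n)$ and height $e^{O(n)}$. It is nonzero for nontrivial $w$, because $\mathrm{SU}(2)$ contains a free group of rank two. There are $e^{O(n)}$ such words.

The map $(a,b)\mapsto(x,y,z)$ is analytic and its image has interior points. It is therefore a submersion almost everywhere, and preimages of null sets are null. Theorem 5.2 with $m=3$ completes the proof. ∎

## 6. Generalizations and open questions

**6.1.** The only feature of one variable used in §4 is Lemma 1.2, which bounds the number of relevant zeros in terms of the height. No such bound is available in several variables, or on the unit circle.

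**Question.** *Can $(2n)^{-CN}$ be replaced by $e^{-CN}$ in Theorem 0.3 when $m\ge2$? Does Theorem 0.2 hold, with $\nu=1$, at almost every point of the unit circle?*

**6.2.** For a fixed height $H\ge3$, (4.4) and (0.1) show that for almost every $\xi$
$$\tfrac1\nu\log H-C\le\limsup_{n\to\infty}\frac{\log(1/w_n(\xi,H))}n\le\tfrac1\nu\log H+C\log\log(3H).$$
The term $\log\log(3H)$ comes from the number of summands in Step 4. We do not know whether it can be replaced by a constant.

**6.3.** The exponent in Theorem 5.2 is best possible. Take $d=\lfloor n^{1/(m+1)}\rfloor$, and let $\mathcal F_n$ consist of the powers $F^{\lfloor n/d\rfloor}$ with $F\in\mathcal P_m(d,e^d)$. This family satisfies the hypotheses for a suitable $A$. By (0.1), at every $\xi$ and for large $n$ it has a member of level $\gg n^{2-1/(m+1)}$. Any improvement of $7/4$ in Theorem 0.4 must therefore use more about trace polynomials than their degrees, heights and number.
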